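\documentclass[10pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}
\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\def\epsilon{\varepsilon}
\def\phi{\varphi}

\begin{document}

\title[Fully irreducibles in polynomial time]{Detection and conjugacy of fully irreducible elements of $\Out(F_r)$ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A word of length $n$ in the Nielsen generators of $\Out(F_r)$ can send a basis of $F_r$ to words whose length is exponential in $n$. We show that one can nevertheless decide, in time polynomial in $n$ and $r$, whether the outer automorphism $\phi$ given by such a word is fully irreducible. If it is, then in polynomial time one can find its stretch factor, decide whether it is geometric and, in the nongeometric case, find its ideal Whitehead graph and index list. We also solve the conjugacy problem for fully irreducibles, and compute their centralizers, in polynomial time. One ingredient is a polynomial time version of Stallings folding for an unbounded number of compressed words.
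\end{abstract}

\maketitle

\section{Introduction}

Let $F_r$ be the free group of rank $r\ge 3$. An outer automorphism $\phi\in\Out(F_r)$ is \emph{fully irreducible} if no nontrivial proper free factor of $F_r$ has a $\phi$-periodic conjugacy class. These elements occupy the place in $\Out(F_r)$ that pseudo-Anosov classes occupy in a mapping class group. Those induced by pseudo-Anosov homeomorphisms of surfaces with one boundary component are called \emph{geometric}.

Every fully irreducible $\phi$ has an attracting lamination $\Lambda_\phi$ and a stretch factor $\lambda(\phi)$ \cite{BH,BFH}. A nongeometric one also has an \emph{ideal Whitehead graph} $\mathcal{IW}(\phi)$, introduced by Handel and Mosher \cite{HM}, which records the asymptotic leaves of $\Lambda_\phi$. This graph determines the index list and the rotationless index, and so tells whether $\phi$ is ageometric or parageometric. In the ageometric case it also tells whether $\phi$ has a single axis in Outer space \cite{MP}.

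Fully irreducibles are the typical elements of $\Out(F_r)$. Rivin \cite{Ri} showed that a simple random walk produces them with probability tending to $1$. Kapovich and Pfaff \cite{KP} determined the typical ideal Whitehead graph for a ``train track directed'' random walk, and Kapovich, Maher, Pfaff and Taylor \cite{KMPT} showed that for a simple random walk it is a union of triangles. These results do not provide a way to analyze a given long product of generators. The experiments reported in \cite{KP} could not go beyond about $85$ steps. The basic obstacle is that the images of a basis under a product of $n$ generators typically have length exponential in $n$.

Full irreducibility is known to be decidable, by work of Kapovich \cite{K14}, Clay--Mangahas--Pettet \cite{CMP} and Feighn--Handel \cite{FH}. The best bound known to us is due to Kapovich \cite{K19}. For fixed $r$ it is polynomial in the length of the images of a basis, and thus exponential in $n$. The conjugacy problem for fully irreducibles is decidable by work of Sela \cite{Se}, Los \cite{Los} and Lustig \cite{Lu}; see also Francaviglia--Martino \cite{FM}. For it we know of no earlier polynomial bound, even in terms of the length of the images. By contrast, Schleimer \cite{Sch} solved the word problem for automorphisms of $F_r$ in polynomial time, using compressed words. For mapping class groups the Nielsen--Thurston type can be found in polynomial time, by Bell--Webb \cite{BW}, Margalit--Strenner--Taylor--Yurtta\c{s} \cite{MSTY} and, uniformly in the surface, Baroni \cite{Ba}.

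We now state our results. By the \emph{Nielsen generators} we mean the automorphisms that multiply one basis element by another, invert one, or exchange two, together with their inverses. All algorithms are deterministic, all bounds are worst-case, and the rank is part of the input. The first result (c.f. Theorem~\ref{T:detect}) concerns a single element.

\begin{theor}\label{T:A}
There is an algorithm which, given $r\ge3$ and a word of length $n$ in the Nielsen generators representing $\phi\in\Out(F_r)$, does the following in time polynomial in $n+r$.
\begin{enumerate}
\item It decides whether $\phi$ is fully irreducible.
\item If so, it computes the algebraic number $\lambda(\phi)$ and decides whether $\phi$ is geometric.
\item If $\phi$ is a nongeometric fully irreducible, it computes $\mathcal{IW}(\phi)$, and hence the index list and the rotationless index of $\phi$.
\end{enumerate}
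\end{theor}

Our main result (c.f. Theorem~\ref{T:conj}) concerns a pair of elements.

\begin{theor}\label{T:B}
There is an algorithm which, given $r\ge3$ and words of length at most $n$ in the Nielsen generators representing $\phi,\psi\in\Out(F_r)$, with $\phi$ fully irreducible, decides in time polynomial in $n+r$ whether $\phi$ and $\psi$ are conjugate. In the same time it produces a representative of every coset $\theta\langle\phi\rangle$ with $\theta\phi\theta^{-1}=\psi$.
\end{theor}

The conjugators are given by straight-line programs for the images of a basis (see Section~\ref{ss:slp}). Taking $\psi=\phi$, we obtain the centralizer of $\phi$, and a polynomial bound for the index of $\langle\phi\rangle$ in it. Together with Rivin's theorem, Theorems~\ref{T:A} and~\ref{T:B} solve the conjugacy problem in $\Out(F_r)$ in polynomial time on generic inputs. They also decide in polynomial time whether $F_r\rtimes_\phi\Z\cong F_r\rtimes_\psi\Z$, provided that $\phi$ is fully irreducible and has no eigenvalue $1$ on homology. Indeed, the fibre is then unique, so the groups are isomorphic exactly when $\psi$ is conjugate to $\phi^{\pm1}$.

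Both proofs use the following result (c.f. Theorem~\ref{T:fold}). Linton \cite{Lin} proved it when the number $m$ of generators is fixed. We need $m$ to grow with the input.

\begin{theor}\label{T:C}
Given straight-line programs for $w_1,\dots,w_m,w\in F_r$, one can decide whether $w\in\langle w_1,\dots,w_m\rangle$ in time polynomial in the total size of the input.
\end{theor}

The algorithms never construct a train track representative of $\phi$. Such a representative is used only in the proofs, where we compare it with the rose along the leaves of $\Lambda_\phi$ (Proposition~\ref{P:coord}). The comparison shows that polynomially many iterations of $\phi$ reveal long leaf segments. From one such segment we describe $\Lambda_\phi$ by a substitution on return words, from which full irreducibility and $\mathcal{IW}(\phi)$ can be read. For conjugacy, we show that only polynomially many suitable systems of return words occur in the relevant range of scales, and that a conjugator must match one for $\phi$ with one for $\psi$.

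Several ideas come from earlier work. The use of compression follows Schleimer \cite{Sch}. The crossing edges of Section~\ref{s:est} form slices of Guirardel's core \cite{Gu}, as studied in \cite{BBC}. Substitutions on return words are due to Durand \cite{Du}, and our way of finding asymptotic leaves is close to that of Barge--Diamond--Holton \cite{BDH}. Lemma~\ref{L:list} is in the spirit of known bounds for repeats in compressed words \cite{PL}.

We have not tried to optimize the degrees of the polynomials, which are large. We end with three problems that we do not solve.

\begin{qst}
Can a train track representative of a fully irreducible be found, in compressed form, in polynomial time?
\end{qst}

\begin{qst}
Are two conjugate fully irreducibles always conjugate by an element of word length linear in $n$, for fixed $r$?
\end{qst}

\begin{qst}
Does Theorem~\ref{T:B} extend to all atoroidal elements of $\Out(F_r)$?
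\end{qst}

\section{Preliminaries}

Throughout, $F=F_r=F(A)$ and $T$ is the Cayley tree of $F$ for the basis $A$. To \emph{trim} a segment or ray by $d$ is to remove length $d$ at each of its endpoints.

\subsection{Words and periods}

A \emph{factor} of a word is a contiguous subword. We write $\per(w)$ for the least period of $w$. We use two classical facts.

\begin{prop}\cite[Chapters 1 and 8]{Lot}\label{P:words}
\begin{enumerate}
\item (Fine--Wilf) A word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.
\item (Critical factorization) Every word $X$ with $|X|\ge2$ can be written as $X=YZ$, with $Y,Z$ nonempty, so that the following holds. If $t$ is a nonempty word, one of $t,Y$ is a suffix of the other, and one of $t,Z$ is a prefix of the other, then $|t|\ge\per(X)$.
\end{enumerate}
\end{prop}

In a reduced word, an occurrence of $u$ shares no letter with an occurrence of $u^{-1}$, since the overlap would be its own inverse. Hence
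\begin{equation}\label{E:space}
\text{distinct occurrences of $u^{\pm1}$ have midpoints at least $\per(u)$ apart.}
\end{equation}

\subsection{Compressed words}\label{ss:slp}

\begin{df}[Programs]
A \emph{straight-line program}, or just a \emph{program}, is a list of rules, each defining a word as a letter or as the concatenation of two earlier words. It represents the last word defined, and its \emph{size} is the number of rules. An \emph{extended} program may also define a word as the inverse of an earlier word, or as a factor of one, specified by two positions written in binary.
\end{df}

The following facts are due to Hagenah, Plandowski, Lohrey, Lifshits and others; see \cite{Loh,Lif,Sch}.

\begin{prop}\label{P:slp}
An extended program can be converted to a program in polynomial time. Given programs for words $u,w$, one can compute in polynomial time the length, the least period and the free reduction of $w$, the longest common prefix of $u$ and $w$, and the first occurrence of $u$ in $w$, if any. The occurrences of $u$ that straddle a given position of $w$ form an arithmetic progression, which can be computed in polynomial time.
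\end{prop}

All words in our algorithms are stored as programs. An automorphism $\Phi$ has \emph{size at most $n$} if $n\ge r$ and the reduced words $\Phi^{\pm1}(a)$, $a\in A^{\pm1}$, are given by programs of total size at most $n$. A product of Nielsen generators has size polynomial in its length and $r$, and $\Phi^i$ has size polynomial in $n$ and $i$. One can test in polynomial time whether an automorphism is inner. Indeed, if it is conjugation by $g$, then for at least one of any two basis letters $a$, the reduced image of $a$ is the word $gag^{-1}$.

Let $W$ be given by a program of size $M$. For each rule $X=YZ$ used in deriving $W$, fix an occurrence of $X$ in $W$, and call the position between $Y$ and $Z$ a \emph{junction}. There are at most $M$ junctions. Every factor of $W$ of length at least $2$ has an occurrence straddling a junction: take the first word of the derivation that contains it.

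\begin{lem}\label{L:anchor}
Given $W$ and an integer $s\ge3$ in binary, one can compute in polynomial time a list of factors of $W$ of length $s$ and least period $>s/3$, called \emph{anchors}, such that every factor $z$ of $W$ with $|z|\ge 2s$ and $\per(z)>s/3$ contains an anchor.
\end{lem}

\begin{proof}
Consider each factor $v$ of length $s$ that begins or ends at a junction. If $\per(v)>s/3$, list $v$. Otherwise extend $v$ in $W$ to the first letter on the right that breaks its least period, and list the factor of length $s$ ending with this letter, if there is one. Do the same on the left. By Fine--Wilf these factors have least period $>s/3$. An occurrence of $z$ straddling a junction contains some $v$. If $\per(v)\le s/3$, it also contains one of the two breaking letters.
\end{proof}

\subsection{Train tracks and laminations}

A \emph{line} $\ell$ is a pair of distinct points of $\partial F$, its \emph{ends}. It has a realization $\ell_S$ in each tree $S$ of Outer space. A \emph{lamination} is a nonempty closed $F$-invariant set of lines, called its \emph{leaves}. A \emph{leaf word} is the label of a segment of $\ell_T$, for a leaf $\ell$. Two distinct leaves are \emph{asymptotic} if they share an end.

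\begin{df}[Asymptotic graph]
For a lamination $\Lambda$, form the graph whose vertices are the ends of leaves and whose edges are the leaves. Let $\W(\Lambda)$ be the union of its components with at least two edges.
\end{df}

We refer to \cite{BH,KP} for the basic language of train track maps.

\begin{prop}\label{P:std}
Let $\phi\in\Out(F)$ be fully irreducible.
\begin{enumerate}
\item \cite{BH,BFH,K14} There is a train track representative $f_0\colon\Gamma\to\Gamma$ of $\phi$ with all vertices of valence at least $3$. Its transition matrix is primitive, and its local Whitehead graphs are connected.
\item \cite{BFH} The lines all of whose finite subpaths occur in paths $f_0^k(e)$ form a minimal lamination $\Lambda_\phi$ without periodic leaves. It satisfies $\Lambda_{\phi^k}=\Lambda_\phi$ for $k\ge1$, and $\Lambda_{\theta\phi\theta^{-1}}=\theta(\Lambda_\phi)$.
\item \cite{BH} There is a nontrivial $\phi$-periodic conjugacy class if and only if $\phi$ is geometric. In that case the periodic classes are the powers of the boundary of the surface.
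\item \cite{HM,MP} If $\phi$ is nongeometric, then $\mathcal{IW}(\phi)=\W(\Lambda_\phi)/F$.
\end{enumerate}
\end{prop}

We use \emph{bounded cancellation} in the following form \cite{BFH,GJLL}. Let $h$ be a lift to universal covers of a homotopy equivalence of finite metric graphs, and let $V$ be the sum of the lengths of the images of the edges. Then $h([x,y])$ lies in the $V$-neighborhood of $[h(x),h(y)]$.

\section{Stallings folds for compressed words}

A \emph{compressed graph} is a finite graph whose oriented edges are labelled by nonempty reduced words, given by programs. We view an edge as a path with one unit edge for each letter, and write $\vol$ for total length. The graph is \emph{folded} if the labels leaving each vertex begin with distinct letters \cite{St}. In a folded graph, a path is determined by its label and its position at any one moment.

The next lemma is a constructive version, for folded graphs, of a theorem of Je\.z \cite{Je} on automata with compressed labels.

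\begin{lem}\label{L:read}
Given a folded compressed graph $K$, a vertex $x$ and a reduced word $w$, one can compute in polynomial time the longest prefix of $w$ that labels a path from $x$, the endpoint of this path, and a program for the sequence of edges that it completes.
\end{lem}

\begin{proof}
Let $K$ have $E$ edges. Call a reduced word $X$ \emph{sparse} if $|X|\ge2$ and $\per(X)\ge|X|/4$. We claim that at most $20E$ paths labelled by a sparse $X$ meet a vertex. Let $X=YZ$ be a critical factorization. Suppose that two distinct paths read the first letter of $Z$ on the same oriented edge, starting at points $z<z'$. The label of $[z,z']$ is a word $t$ as in Proposition~\ref{P:words}(2), so $z$ and $z'$ are at least $|X|/4$ apart. If a path meets a vertex, its point $z$ is within $|X|$ of an end of the edge. So there are at most $10$ such paths for each oriented edge, as claimed.

We read $w$ recursively, following its program, and stop at the first letter that cannot be read. A reading that meets no vertex is handled by one prefix comparison. The other readings of a sparse word are computed once, from shorter words of the program, and are then stored. By the claim there are few of them.

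Let $X$ be a word of the program with $\per(X)<|X|/4$. Write $X=U^kU'$, where $|U|=2\per(X)$ and $|U|\le|U'|<2|U|$. By Fine--Wilf, $U$ and $U'$ are sparse. Each is a concatenation of polynomially many words of the program shorter than $X$, and we store their readings as well. To read $U^k$, we skip by one prefix comparison each stretch of copies of $U$ that meet no vertex. After at most $20E+1$ other copies a starting point repeats, so that the path has closed up. We then skip, by one division, as many full turns as fit in $U^k$, and read the remaining partial turn.

In total there are polynomially many stored readings, each requiring polynomially many operations. Recording how they are concatenated gives the required program.
\end{proof}

\begin{thm}\label{T:fold}
Given programs for $w_1,\dots,w_m,w\in F$, one can compute in polynomial time a folded compressed graph representing $\langle w_1,\dots,w_m\rangle$, and decide whether $w$ lies in this subgroup. If it does, one can compute a program expressing $w$ as a word in the $w_i$.
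\end{thm}

\begin{proof}
Start with the rose whose petals are labelled by the nontrivial reduced words $w_i$. Add a petal labelled by a new letter, which serves only to mark the base vertex. The algorithm works in rounds. Before each round we prune vertices of valence one and erase vertices of valence two, reducing the new labels. An edge with empty label is collapsed, or deleted if it is a loop. The resulting graph $G$ has at most $E=3m+3$ edges. The \emph{core} of a graph is its largest subgraph without vertices of valence $0$ or $1$. It may be empty or disconnected.

\emph{A round.} Order the edges $e_1,e_2,\dots$ of $G$ by increasing length, and let $C_i$ be the core of $e_1\cup\dots\cup e_i$. Suppose that we have performed folds inside $C_{i-1}$ so that its image $K$ is folded, and that $C_i\neq C_{i-1}$. Then $e_i\subset C_i$, and $C_i-e_i$ is built from $C_{i-1}$ by adding isolated vertices and edges with a free endpoint. Add these to $K$ one at a time, folding each edge along $K$ as far as possible by Lemma~\ref{L:read}. The graph $K$ remains folded.

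Now fold $e_i$ along $K$ as far as possible, first from one end and then from the other. If a nonempty part of $e_i$ remains, add it to $K$. If this part is a loop, also fold its two ends together as far as possible. The image of $C_i$ is then folded, and we go on to the next index. If instead $e_i$ is absorbed entirely, the round \emph{fails}, and we begin a new round with the current graph. A round that does not fail produces a folded graph.

\emph{The number of rounds.} A fold either lowers the rank, which happens at most $m$ times, or is a homotopy equivalence. For a subgraph $H$ equal to its core put $c(H)=b_1(H)-\chi(H)$. For $L>0$ put
\[
P_L(G)=\max_H\,\bigl(L\,c(H)-\vol(H)\bigr),\qquad\text{so that}\qquad 0\le P_L(G)\le 2(m+1)L .
\]
Under folds that are homotopy equivalences, the core of the image of $H$ has no smaller first Betti number, no more components and no larger volume than $H$. So $P_L$ does not decrease.

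If $H\subsetneq H'$ are cores, then $c(H')\ge c(H)+1$. Indeed $b_1(H')\ge b_1(H)$ and $\chi(H')\le\chi(H)$, and the latter is an equality only if $H'$ is the disjoint union of $H$ and some circles. Therefore a subgraph realizing $P_L$ contains every core of volume less than $L$.

Suppose that a round fails at $e_i$ without lowering the rank. Choose a power $L$ of $2$ with $E|e_i|<L\le 2E|e_i|$. Since $\vol(C_i)\le E|e_i|$, a subgraph $H$ realizing $P_L(G)$ contains $C_i$. Its image has volume at most $\vol(H)-|e_i|$. So $P_L$ increases by at least $L/2E$. Between two drops of rank this happens at most $4E(m+1)$ times for each $L$, and only polynomially many $L$ occur.

\emph{Sizes.} Each round creates polynomially many labels in terms of $m$, and each is a factor, an inverse or a concatenation of earlier labels. So all labels belong to one extended program of polynomial size.

Finally, give each edge a second label, a program for a word in symbols for the petals, so that the two labels of each based loop represent the same element. When part of an edge $e$ is folded along a path $\gamma$, the rest of $e$ receives the second label of $\gamma^{-1}e$. When an edge is subdivided, one part keeps its second label. When the ends of a loop are folded together, the remaining loop keeps it. When an edge is collapsed, its second label is absorbed by the other edges at an endpoint different from the base vertex. Second labels do not affect the folding, so each step adds polynomially many rules for them. Reading $w$ in the final graph completes the proof.
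\end{proof}

\section{Uniform estimates for the attracting lamination}\label{s:est}

\begin{conv}\label{C:main}
Let $\phi$ be given by an automorphism of size at most $n$. A number is \emph{controlled} if it is at most $2^{P(n)}$, for a polynomial $P$ independent of $r$ and $\phi$. Put $\kappa=30r^2$, and let $\Phi$ be the $\kappa$-th power of the given automorphism. The number
\[
C=\sum_{a\in A}\bigl(|\Phi(a)|+|\Phi^{-1}(a)|\bigr)
\]
is controlled. For a segment $I=[x,y]$ between vertices of $T$, let $\Phi_\sharp(I)$ be $[\Phi(x),\Phi(y)]$ trimmed by $C$. By bounded cancellation, if $I\subset\ell_T$ then $\Phi_\sharp(I)\subset(\Phi\ell)_T$.

In the rest of this section $\phi$ is fully irreducible and $\Lambda=\Lambda_\phi$. Let $f=f_0^\kappa$, with $f_0$ as in Proposition~\ref{P:std}. Give $\Gamma$ the metric of volume $1$ in which $f$ stretches all edges by the same factor $\lambda$. Let $S$ be the universal cover of $\Gamma$, and let $h\colon S\to S$ be the lift of $f$ corresponding to $\Phi$. For each leaf $\ell$, the map $h\colon\ell_S\to(\Phi\ell)_S$ is a homothety of ratio $\lambda$.
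\end{conv}

\begin{lem}\label{L:S}
We have $3\le\lambda\le C$, and the following hold in $S$ for $t\ge1$ and $k\ge1$.
\begin{enumerate}
\item A leaf segment of length $2\lambda^3t$ contains a translate of every leaf segment of length at most $t$.
\item If a line $\ell$ contains a leaf segment $I$, then $\Phi^k\ell$ contains $h^k(I)$ trimmed by $\lambda^k$.
\item If two leaves intersect, then the intersection of their images under $h^k$ lies within $\lambda^k$ of the image of their intersection.
\end{enumerate}
\end{lem}

\begin{proof}
The graph $\Gamma$ has fewer than $3r$ edges and fewer than $18r^2$ turns. The set of turns taken by the paths $f_0^k(e)$ grows with $k$, and is constant once it fails to grow. By Wielandt's bound, the transition matrix of $f_0^{9r^2}$ is positive. So each path $f(e)$ crosses every edge and every turn taken by $\Lambda$. In particular $\lambda\ge3$, and all edge lengths lie in $[1/\lambda,1]$. Also $\lambda\le C$, since $\lambda$ is the growth rate of $\Phi$.

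For (1), choose $k\ge1$ with $\lambda^{k-2}<t\le\lambda^{k-1}$. Each leaf is a union of consecutive segments $h^k(e)$, which have length at least $t$. So a leaf segment of length at most $t$ lies in two adjacent ones, and has a translate in every $h^{k+1}(e)$. The latter segments have length less than $\lambda^3t$, and (1) follows.

Parts (2) and (3) follow from bounded cancellation for $h^k$, with $V=\lambda^k$. For (3), apply it to the segment joining two points, one on each leaf, with the same image.
\end{proof}

\begin{lem}\label{L:overlap}
Let $\ell^+,\ell^-$ be lines that are disjoint in $T$, and let $m\ge1$. The label of the intersection of $\Phi^m\ell^+$ and $\Phi^m\ell^-$ in $T$ is a concatenation of at most $6mC^3$ factors of words $\Phi^i(a)$, where $a\in A^{\pm1}$ and $0\le i<m$.
\end{lem}

\begin{proof}
Let $I_i$ be the nearest point projection of $\Phi^i\ell^-$ to $\Phi^i\ell^+$ in $T$. Let $j\le m$ be the last index at which these lines are disjoint, so that $I_j$ is a vertex. Let $j<i\le m$, and let $x$ be a vertex of $I_i$. Then $x$ is within $C$ of $\Phi(x^+)$ and of $\Phi(x^-)$, for some vertices $x^\pm$ of $\Phi^{i-1}\ell^\pm$. Hence $d(x^+,x^-)\le2C^2$. The segment $[x^+,x^-]$ contains a vertex $y$ of $I_{i-1}$, and $x=\Phi(y)c$ with $|c|\le3C^3$.

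Iterating this for both endpoints of $I_m$, we express its label as a product in $F$ of at most $6mC^3$ words $\Phi^i(a)$. The reduction of such a product is a concatenation of one factor from each.
\end{proof}

The next proposition is the key estimate. We have no a priori bound for the distance from $T$ to $S$ in Outer space. The proposition compares the two trees along the leaves without such a bound.

\begin{prop}\label{P:coord}
After changing the marking of $S$ by a power of $\Phi$, there are a controlled number $Q\ge100$ and an $F$-equivariant family of weakly monotone maps $p=p_\ell$, for $\ell\in\Lambda$, from the vertices of $\ell_T$ to $\ell_S$, with the following properties. For a segment or ray $I\subset\ell_T$, let $p(I)$ denote the convex hull of its image.
\begin{enumerate}
\item We have $d(x,y)/Q-Q\le d(p(x),p(y))\le Q\,d(x,y)+Q$.
\item Let $\ell'$ be any line. If $I\subset\ell'_T$, then $\ell'_S$ contains $p(I)$ trimmed by $Q$. If $p(I)\subset\ell'_S$, then $\ell'_T$ contains $I$ trimmed by $Q$. If $\ell'$ is a leaf containing $I$, then $p_\ell=p_{\ell'}$ on $I$ trimmed by $Q$.
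\item If $I=[x,y]$ has length at least $Q$ and $m\ge1$, then $\Phi_\sharp^m(I)$ is nonempty, and $p$ sends its endpoints to within $Q\lambda^m$ of $h^m(p(x))$ and $h^m(p(y))$.
\item For $t\ge1$, a leaf word of length at least $Qt$ contains every leaf word of length at most $t$, or its inverse.
\item Every leaf word of length at most $t$ is a factor of some $\Phi^i(a)$, with $a\in A^{\pm1}$ and $0\le i\le\log_2(Qt)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The maps $p$.} An oriented edge $e$ of $S$ or $T$ divides $\partial F$ into the set $U^-(e)$ of ends behind it and the set $U^+(e)$ of ends ahead of it. An edge $e$ of $S$ \emph{crosses} an edge $\epsilon$ of $T$ if all four sets $U^\pm(e)\cap U^\pm(\epsilon)$ are nonempty. Only finitely many edges cross a given $\epsilon$, since the sets $U^\pm(\epsilon)$ are closed and disjoint. Let $\omega(S)$ be the greatest length of a leaf segment in $S$ made of edges that all cross one edge $\epsilon$ of $T$. Such a segment lies on a line $\ell^+$ with both ends in $U^+(\epsilon)$, and on a line $\ell^-$ with both ends in $U^-(\epsilon)$. These two lines are disjoint in $T$.

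Suppose for now that $\omega(S)<3$. Orient a leaf $\ell$, and let $\epsilon$ be an edge of $\ell_T$. Say that an edge $e$ of $\ell_S$ is \emph{before} $\epsilon$ if $U^-(e)\subset U^-(\epsilon)$, and \emph{after} $\epsilon$ if $U^+(e)\subset U^+(\epsilon)$. The edges before $\epsilon$ form an initial ray of $\ell_S$, those after $\epsilon$ form a terminal ray, and all others cross $\epsilon$. The two rays share at most one edge. So their endpoints are less than $3$ apart, and we let $p_\ell(\epsilon)$ be the point midway between them. This point depends monotonically on $\epsilon$, and does not depend on the orientation. The definitions give:
\begin{enumerate}
\item[(a)] A line that contains the $3$-neighborhood of $p_\ell(\epsilon)$ in $\ell_S$ passes through $\epsilon$ in $T$. If it is a leaf, it assigns the same point to $\epsilon$.
\item[(b)] A line through two edges $\epsilon_1,\epsilon_2$ of $\ell_T$ contains, in $S$, the segment $[p_\ell(\epsilon_1),p_\ell(\epsilon_2)]$ trimmed by $3$.
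\end{enumerate}
By (a) and Lemma~\ref{L:S}(1) we also have:
\begin{enumerate}
\item[(c)] Every segment of $\ell_S$ of length $12\lambda^3$ contains the $3$-neighborhood of some $p_\ell(\epsilon)$.
\end{enumerate}

\emph{The marking.} For $j\in\Z$, let $S_j$ be $S$ marked so that $\ell_{S_j}=(\Phi^j\ell)_S$. If $\omega(S_j)\ge3$, then Lemma~\ref{L:S}(2), applied to the lines $\ell^\pm$, gives $\omega(S_{j+k})\ge\lambda^k$ for all $k\ge1$. As $\omega(S_0)$ is finite, $\omega(S_j)<3$ for all sufficiently negative $j$.

This cannot hold for all $j$. To see this, take two lines with four distinct ends that share a leaf segment of length $3$ in $S_0$. In $S_j$, for $j\ge1$, they share a leaf segment of length $\lambda^j$. If $\omega(S_j)<3$ for all $j$, then by (a) and (c) they share infinitely many edges of $T$, which is absurd.

So we may assume that $\omega(S_0)<3\le\omega(S_1)$. Then (a), (b) and (c) hold in $S=S_0$. Moreover, there are lines $\ell^\pm$, disjoint in $T$, such that
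\begin{equation}\label{E:share}
\Phi^{k+1}\ell^+\text{ and }\Phi^{k+1}\ell^-\text{ share a leaf segment of length $\lambda^k$ in $S$, for all $k\ge1$.}
\end{equation}

\emph{Proof of (1), (2) and (4).} For $k=7$, the segment in \eqref{E:share} contains a translate of every leaf segment of length $7$. By (a), the number of edges $\epsilon$ with $p_\ell(\epsilon)$ in a given unit segment is therefore at most the length of $\Phi^8\ell^+\cap\Phi^8\ell^-$ in $T$. By Lemma~\ref{L:overlap} this is at most $48C^{11}$. For a vertex $x$ of $\ell_T$, let $p_\ell(x)$ be the point midway between the images of the two adjacent edges. The bound just obtained and (c) give (1). With (a) and (b) they give (2). Part (4) follows from (1), (2) and Lemma~\ref{L:S}(1). Here and below we enlarge $Q$ finitely many times.

\emph{Proof of (3).} Let $x$ be a vertex of $\ell_T$, and let $x^*$ be a vertex of $(\Phi\ell)_T$ within $C$ of $\Phi(x)$. Choose a line $\ell'$ that meets $\ell_T$ exactly in the terminal ray from $x$. By bounded cancellation, the common ray of $\Phi\ell$ and $\Phi\ell'$ in $T$ begins within $2C$ of $x^*$. By (2) and Lemma~\ref{L:S}(2), their common ray in $S$ begins at most a controlled distance after $h(p(x))$. By (1) and (2), then, $p(x^*)$ lies at most a controlled distance after $h(p(x))$. Reversing the orientation, we find that $d(p(x^*),h(p(x)))\le Q_1$ for a controlled $Q_1$. After $m$ applications of $\Phi_\sharp$ the error is at most $Q_1(1+\lambda+\dots+\lambda^{m-1})\le Q_1\lambda^m$. If $I$ is longer than a suitable controlled number, this also shows inductively that no iterate is empty.

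\emph{Proof of (5).} By \eqref{E:share}, (1) and (2), the lines $\Phi^{k+1}\ell^\pm$ share in $T$ a leaf segment of length at least $3^k/Q_2-Q_2$, for a controlled $Q_2$. By Lemma~\ref{L:overlap}, some $\Phi^i(a)$ with $i\le k$ contains a leaf word of length at least
\[
\frac{3^k/Q_2-Q_2}{6(k+1)C^3}.
\]
If $2^k/t$ exceeds a suitable controlled number, then (4) applies to this word, and (5) follows.
\end{proof}

The conclusions persist when $Q$ is increased. So we may take $Q=2^{P(n)}$ for a fixed polynomial $P$, and our algorithms may use this number.

\section{Return words and substitution models}\label{s:model}

In this section all lines are realized in $T$, and $\phi\in\Out(F)$ is arbitrary.

\subsection{Markers and models}

\begin{df}[Markers, returns and codes]
Let $u$ be a nonempty reduced word and let $J=[1,u]\subset T$. A \emph{marker} of a line, ray or segment is an element $g\in F$ such that $gJ$ lies on it. We order the markers of an oriented line by the midpoints of the segments $gJ$. If $g,g'$ are consecutive markers, then $g^{-1}g'$ is a \emph{return}. The sequence of returns is the \emph{code}.

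For $1\ne b\in F$, let $J_b$ be the convex hull of $J\cup bJ$. If $J_b$ is a segment, it extends $J$ beyond exactly one endpoint, which we call the \emph{side} of $b$.
\end{df}

Any interior point of $J$ gives the same order as the midpoint, since occurrences of $u$ and $u^{-1}$ do not overlap. Given programs for $u$ and for the label of a segment, one can compute in polynomial time the set of its returns and a program for its code. This is done rule by rule. For a rule $X=YZ$, the occurrences of $u^{\pm1}$ that straddle the two parts form an arithmetic progression. They contribute a power of one return and at most two further returns.

\begin{df}[Model]\label{D:model}
A \emph{model} for $\phi$ consists of a word $u$ as above, an automorphism $\Xi$ representing a positive power of $\phi$, and a finite set $B=B^{-1}\subset F-\{1\}$, satisfying the four conditions below.
\begin{enumerate}
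\item[(M1)] The set $B$ generates $F$. For $b\in B$, the hull $J_b$ is a segment whose only markers are $1$ and $b$.
\item[(M2)] For $b\in B$, the hull $J_{\Xi(b)}$ is a segment. Its code $\sigma(b)$, read from $1$ to $\Xi(b)$, is a word of length at least $7$ in the alphabet $B$, and contains $c$ or $c^{-1}$ for each $c\in B$.
\item[(M3)] The first letter of $\sigma(b)$ depends only on the side of $b$, and the two letters so obtained have different sides.
\end{enumerate}
Let $\mathcal L$ be the set of factors of the words $\sigma^j(b)$. A \emph{fork} is a pair $(xy,xy')$ of words in $\mathcal L$ with $|x|=|y|=|y'|=6$, where $y$ and $y'$ begin with different letters.
\begin{enumerate}
\item[(M4)] For each fork, at least $7$ letters of each of $\sigma(y),\sigma(y')$ remain after their longest common prefix is deleted.
\end{enumerate}
\end{df}

A word in $B$ is the code of a segment if and only if $b^{-1}$ and $c$ have different sides for each of its factors $bc$. So every word of $\mathcal L$ is a code, by (M3). Let $\Lambda_\sigma$ be the set of lines whose code is bi-infinite and has all its finite factors in $\mathcal L$. By (M2), this is a minimal lamination.

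\begin{lem}\label{L:model}
For any model the following hold.
\begin{enumerate}
\item We have $\Xi(\Lambda_\sigma)=\Lambda_\sigma$. For a leaf $\ell$, the automorphism $\Xi$ sends markers of $\ell$ to markers of $\Xi\ell$, and the code of $\Xi\ell$ is obtained by applying $\sigma$ to the code of $\ell$.
\item No nontrivial element of $F$ fixes an end of a leaf.
\item Let $c$ be a product of $q\ge1$ elements of $B$, and let $j\ge1$. Then $\Xi^j(c)$ is a product of $q$ leaf words. There are leaves $\ell_i$, $i\in\Z$, such that $\ell_{i+q}=\Xi^j(c)\ell_i$, and such that $\ell_i$ and $\ell_{i+1}$ share at least $7^{j-1}$ edges.
\end{enumerate}
\end{lem}

\begin{proof}
If $\ell$ has markers $g_i$, then applying $\sigma$ to its code gives the code of a leaf with markers including the $\Xi(g_i)$. This leaf has the same ends as $\Xi\ell$. Minimality now gives (1).

If (2) fails, then the axis of some element is a leaf, since $\Lambda_\sigma$ is closed. By minimality it is the only leaf up to translation. But $\Xi$ multiplies the number of markers per period by at least $7$, a contradiction.

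The word $\Xi^j(b)$ labels part of the leaf segment coded by $\sigma^j(b)$, which gives the first claim of (3). Choose $g_i\in F$ with $g_{i-1}^{-1}g_i\in B$ and $g_{i+q}=cg_i$. Choose, equivariantly under $c$, a leaf with markers $g_{i-1},g_i$, and let $\ell_i$ be its image under $\Xi^j$. By (M3), the codes of $\ell_i$ and $\ell_{i+1}$ agree for $7^{j-1}$ letters on each side of their common marker $\Xi^j(g_i)$.
\end{proof}

\subsection{Asymptotic leaves}

\begin{prop}\label{P:W}
Given programs for $u$, $\Xi$ and $B$, one can check (M1)--(M4) in polynomial time. If they hold, then $\W(\Lambda_\sigma)/F$ is finite. One can compute it in polynomial time, together with generators for the stabilizer of one component of $\W(\Lambda_\sigma)$ in each orbit.
\end{prop}

\begin{proof}
We check that $B$ generates $F$ by Theorem~\ref{T:fold}, and the rest of (M1)--(M3) by computing codes. The words of length $2$ in $\mathcal L$ are those in the $\sigma(b)$, together with one word and its inverse determined by (M3). The words of length $12$ are the factors of that length in their images under $\sigma^2$. So we can list the forks and check (M4).

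Orient two asymptotic leaves away from their common end. They have a last common marker, and the six returns on each side of it form a fork. By (M4), the fork of the image of the pair under $\Xi$ is determined by the fork of the pair. This defines a computable self-map $D$ of the set of forks. Since $\Xi$ permutes the asymptotic pairs, the fork of a pair lies in the image of every power of $D$, and is therefore periodic.

By (M2) and (M4), all three legs of a fork grow without bound under iteration of $\sigma$. Thus a fork of period $k$ is contained in its image under $\sigma^k$, and the increasing union of its images under the $\sigma^{jk}$ is an asymptotic pair. Any pair with this fork is a translate of that union, because its preimages under the $\Xi^{jk}$ have the same fork. So orbits of ordered asymptotic pairs correspond bijectively to periodic forks. In particular $\W(\Lambda_\sigma)/F$ is finite.

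It remains to determine when leaves $\ell,\ell'$ taken from two such pairs are translates, and by which element. Let $k$ be the product of the two periods. Then $\Xi^k\ell=g\ell$ for a computable $g\in F$, which is unique by Lemma~\ref{L:model}(2). Index the markers of $\ell$ by $\Z$, with $0$ at the fork. The map $x\mapsto g^{-1}\Xi^k(x)$ induces a map $\eta$ on the indices. The difference $\eta(i)-i$ is increasing, negative at $-6$, and positive at $6$.

If $\ell=a\ell'$, the same description holds around the second fork. So the second fork has index between $-12$ and $12$, which leaves $25$ candidates for $a$. For each candidate we test whether $\Xi^k(a\ell')=g(a\ell')$ with the same $g$, and whether the markers $\pm6$ of $\ell$ are among the markers of $a\ell'$ of index between $-18$ and $18$. These conditions are necessary. They are sufficient, since the iterates of those two markers then lie on both leaves and converge to the ends of $\ell$.

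We now know the orbits of edges of $\W(\Lambda_\sigma)$, and the group elements that realize each adjacency between edges. This gives the quotient graph, and its cycles give generators for the stabilizers.
\end{proof}

\subsection{A criterion for full irreducibility}

\begin{thm}\label{T:crit}
Suppose that $\phi$ has a model. Then $\phi$ is fully irreducible if and only if the stabilizer of each component of $\W(\Lambda_\sigma)$ has trivial image in $H_1(F;\Z/2)$. In this case $\Lambda_\sigma=\Lambda_\phi$, and $\phi$ is geometric if and only if one of these stabilizers is nontrivial.
\end{thm}

\begin{proof}
Write $\W=\W(\Lambda_\sigma)$.

\textbf{Claim 1.} \emph{An element $c\ne1$ has a $\phi$-periodic conjugacy class if and only if it stabilizes a component of $\W$.}

The action of $F$ on $\W$ is free, and some power of $\Xi$ acts trivially on the finite graph $\W/F$. After composition with an inner automorphism, this power fixes a given component pointwise. It then fixes every element of the stabilizer of that component.

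Conversely, let $c$ have a periodic class. By Lemma~\ref{L:model}(3), for a fixed $q$ and arbitrarily large $N$ there are leaves $\ell^N_i$ with $\ell^N_{i+q}=c\ell^N_i$, consecutive ones sharing $N$ edges. The axis of $c$ is not a leaf, so the projections of leaves to it have bounded diameter. After translating by powers of $c$, we may assume that the projections of the $\ell^N_0$ lie in a bounded set.

Pass to a subsequence along which, for each $i$, the ends of $\ell^N_i$ converge. The limit set $E_i\subset\partial F$ is a leaf or a single point. We have $E_{i+q}=cE_i$, and $E_i\cap E_{i+1}\neq\emptyset$ because the overlaps grow. The points of $E_0$ are not ends of the axis of $c$, so $\bigcup E_i$ is infinite. It therefore lies in a component of $\W$, which is stabilized by $c$.

\textbf{Claim 2.} \emph{If a nontrivial proper free factor $H$ has a $\phi$-periodic conjugacy class, then so does every element of $H$.}

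Let $T_H\subset T$ be the minimal subtree of $H$. We first show that leaf segments in $T_H$ have bounded length. Otherwise, by compactness and minimality, every leaf lies in a translate of $T_H$. Since $H$ is finitely generated and malnormal, distinct translates have uniformly bounded overlap. For large $j$, each chain of leaves in Lemma~\ref{L:model}(3) then lies in a single translate, which is stabilized by $\Xi^j(c)$. As $c$ is arbitrary, every element of $F$ is conjugate into $H$, which is false.

Now let $c\in H$ be a product of $q$ elements of $B$. A cyclic reduction of $\Xi^j(c)$ is a concatenation of at most $q$ leaf words. For infinitely many $j$ it labels a segment of $T_H$, and so has bounded length. Hence the class of $c$ is periodic.

We can now prove the theorem. If $\phi$ is not fully irreducible, then by the two claims a primitive element stabilizes a component of $\W$. Such an element is nonzero in $H_1(F;\Z/2)$. If $\phi$ is fully irreducible, then by Claim~1 and Proposition~\ref{P:std}(3) a nontrivial stabilizer exists exactly when $\phi$ is geometric. Its elements are then conjugate to powers of the boundary, which vanishes in homology modulo $2$.

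Finally, for fully irreducible $\phi$, let $c$ be represented by a legal loop in $\Gamma$. The words $\Xi^j(c)$ contain arbitrarily long leaf words of $\Lambda_\phi$, and are concatenations of boundedly many leaf words of $\Lambda_\sigma$. So these two minimal laminations have a common leaf, and are equal.
\end{proof}

\section{Detecting fully irreducibles}

We return to the notation of Convention~\ref{C:main} and Proposition~\ref{P:coord}.

\begin{lem}\label{L:gen}
Let $\phi$ be fully irreducible and let $u$ be a nonempty leaf word of $\Lambda_\phi$. Then the returns of the leaves of $\Lambda_\phi$ generate $F$.
\end{lem}

\begin{proof}
Let $H$ be the subgroup that they generate. The markers of a leaf lie in a single coset $gH$, and two leaves with a common marker have the same coset. For large $k$, any two leaves through one edge of $S_{-k}$ share a long segment in $S$, hence in $T$, and so have a common marker. This assigns a coset to each edge of $S_{-k}$, equivariantly. Two edges on one leaf have the same coset. Since the local Whitehead graphs are connected, all edges have the same coset. It is fixed by $F$, so $H=F$.
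\end{proof}

\begin{prop}\label{P:find}
There is a polynomial time algorithm which, given $\phi\in\Out(F)$, either outputs a model for $\phi$ or reports failure. It outputs a model whenever $\phi$ is fully irreducible.
\end{prop}

\begin{proof}
Put $s=Q^{10}$, and let $m$ be least with $3^m\ge s^{10}$. We try in turn each anchor $u$ of length $s$ of each word $\Phi^i(a)$, where $a\in A^{\pm1}$ and $0\le i\le\log_2(2Q^2s)$. Let $J^\circ$ be the middle segment of $J=[1,u]$ of length $s/8$. We compute the segment $\Phi_\sharp^m(J^\circ)$ and its code. We let $B$ consist of its returns and their inverses, let $k$ be its second marker, and put $\Xi(x)=k^{-1}\Phi^m(x)k$. We then test (M1)--(M4) by Proposition~\ref{P:W}. If a step is undefined or a test fails, we discard $u$.

The programs must not grow too fast during the $m$ applications of $\Phi_\sharp$. After each application we therefore search for the current label in the words $\Phi^i(a)$ with $i\le\log_2(QC^ms)$, and store it as a factor of one of them. If it is not found, we discard $u$. By Proposition~\ref{P:coord}(5) this does not happen when $\phi$ is fully irreducible and $u$ is a leaf word. The endpoints of the segment are products of images of an endpoint of $J^\circ$ and of the trimmed words, under powers of $\Phi$. So the algorithm runs in polynomial time.

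Let $\phi$ be fully irreducible. Below, (1)--(5) refer to Proposition~\ref{P:coord}. Leaves are not periodic, so there are more than $s$ leaf words of length $s$, by the Morse--Hedlund theorem. By (4), a leaf word of length $2Qs$ contains them all up to inversion, and so has least period $>s/3$. By (5) and Lemma~\ref{L:anchor}, one of the anchors $u$ is a leaf word. We show that it gives a model.

By (4), $J_b$ has length at most $Qs+2$ for each return $b$ of a leaf. So a leaf segment of length $s^2$ has at least $8$ markers, and has every such return up to inversion. By \eqref{E:space}, the segments $gJ^\circ$, for the markers $g$ of a leaf $\ell$, are separated by gaps of length at least $s/8$. By (1) and (3), their images under $\Phi^m_\sharp$ lie on $\Phi^m\ell$ in the same order, and both the images and the gaps between them have length at least $s^2$. The image of $gJ^\circ$ has the marker $\Phi^m(g)k$. Hence the elements $\Xi(g)$ are markers of $\Xi\ell=k^{-1}\Phi^m\ell$, in the same order.

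It follows that $B$ is the set of all returns of leaves, so that (M1) holds by Lemma~\ref{L:gen}. It also follows that (M2) holds, and that every word of $\mathcal L$ codes a leaf segment. Condition (M3) holds because $k$ has a neighboring marker on each side within $\Phi^m_\sharp(J^\circ)$.

For (M4), realize a fork $(xy,xy')$ by leaves $\ell,\ell'$ with last common marker $g_0$, and let $g_1,g_2,\dots$ be the next markers of $\ell$. The common part of $\ell_T$ and $\ell'_T$ ends at a vertex $v$ before the end of $g_1J$. By \eqref{E:space}, the segment $g_5J^\circ$ begins at least $s/3$ after $v$. By (1) and (2), the common part in $S$ ends at most $2Q^2$ after $p(v)$. By Lemma~\ref{L:S}(3), the common part of $\Phi^m\ell$ and $\Phi^m\ell'$ in $S$ ends at most $(2Q^2+1)\lambda^m$ after $h^m(p(v))$. On the other hand, $p(\Phi_\sharp^m(g_5J^\circ))$ begins at least $(s/(3Q)-2Q)\lambda^m$ after that point. By (2), $\Xi(g_5)$ is therefore not a marker of $\Xi\ell'$. So the image of the sixth letter of $y$ lies beyond the common prefix of $\sigma(y)$ and $\sigma(y')$. The same holds for $y'$, and (M4) follows.
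\end{proof}

\begin{thm}\label{T:detect}
The conclusions of Theorem~\ref{T:A} hold for $\phi$ given by any automorphism of size at most $n$.
\end{thm}

\begin{proof}
Run the algorithm of Proposition~\ref{P:find}. If it reports failure, $\phi$ is not fully irreducible. Otherwise compute $\W(\Lambda_\sigma)/F$ and the stabilizers by Proposition~\ref{P:W}. The homology class of a compressed word is computed rule by rule. So Theorem~\ref{T:crit} decides whether $\phi$ is fully irreducible, and whether it is geometric. In the nongeometric case the graph we have computed is $\mathcal{IW}(\phi)$.

The length of $\Xi^j(b)$ is comparable to that of $\sigma^j(b)$, uniformly in $j$, and $B$ generates $F$. So the growth rate $\lambda(\phi)^{\kappa m}$ of $\Xi$ is the spectral radius of the incidence matrix of $\sigma$. If $\chi$ is the characteristic polynomial of this matrix, then $\lambda(\phi)$ is the largest real root of $\chi(t^{\kappa m})$.
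\end{proof}

\section{The conjugacy problem}

\begin{df}[Thin words and equivalence]
Let $\phi$ be fully irreducible. A leaf word $z$ of $\Lambda_\phi$ is \emph{thin} if $|z|\ge1000$ and no edge of a leaf lies in more than $10$ occurrences of $z^{\pm1}$ on that leaf. Two leaf words are \emph{equivalent} if they label segments of $T$ that have a common edge and lie on exactly the same leaves.
\end{df}

On all leaves, equivalent words have the same markers in the same order, up to right multiplication by one fixed element of $F$. So their codes agree up to simultaneous conjugation.

\begin{lem}\label{L:list}
Given a fully irreducible $\phi$ and a controlled number $L$, one can compute in polynomial time a list of leaf words of controlled length, such that every thin leaf word of length at most $L$ is equivalent to a word of the list.
\end{lem}

\begin{proof}
By iterating the substitution of a model and using Proposition~\ref{P:coord}(4), compute a leaf word $W$ containing all leaf words of length at most $5L$, up to inversion. Let $M$ be the size of its program. Let $z$ be thin with $|z|\le L$, and let $s$ be the power of $2$ with $|z|/200<s\le|z|/100$. We may assume that $z$ occurs in $W$.

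We first find a factor $v$ of $z$, among polynomially many candidates, such that any leaf word of length $10|z|$ contains at most $N_0$ occurrences of $v^{\pm1}$. Here $N_0$ is an absolute constant. If $\per(z)>s/3$, then an anchor of length $s$ will do, by Lemma~\ref{L:anchor} and \eqref{E:space}.

Suppose that $q=\per(z)\le s/3$. By a \emph{run} we mean a leaf word of period $q$ which has a factor of length $q$ in common with $z$. Since $z$ is thin, every run has length less than $|z|+11q$. An occurrence of $z$ straddling a junction contains a word of length $s$ adjacent to that junction, whose least period is $q$ by Fine--Wilf. Extend this word to a maximal run in $W$, and trim the run by $11q$ to obtain $v$. Then $v$ is determined by the junction, a choice of side, and $s$. It is a factor of $z$, of length at least $|z|-22q$. Two occurrences of $v$ at distance at most $|z|/2$ lie in a common run, and a run contains at most $34$ occurrences. So $v$ is as required.

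A \emph{context} of $v$ is a leaf word $xvy$ with $|x|=|y|=200s$. Each context, or its inverse, has an occurrence in $W$ straddling a junction. So there are at most $N_0M$ contexts, and we can list them by finding the occurrences of $v^{\pm1}$ near the junctions. Consider the contexts that contain $z$ in its position relative to $v$, and let $z^+$ be the largest extension of $v$ on which they all agree. A leaf through $z$ passes through one of these contexts, so $z^+$ is equivalent to $z$. Moreover, $z^+$ is determined by three contexts: one that contains it, one that agrees with the first for the shortest distance on the left, and one that does so on the right.

The algorithm runs through all powers $s$ of $2$ up to $L$, and all candidates $v$ of length at most $200s$. It discards $v$ if it finds more than $N_0M$ occurrences with a context straddling a junction. Otherwise it lists the words determined by all triples of contexts found.
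\end{proof}

\begin{lem}\label{L:match}
Let $\phi,\psi$ be fully irreducible, given by automorphisms of size at most $n$, and let $\theta\phi\theta^{-1}=\psi$. Then there are thin leaf words $z$ of $\Lambda_\phi$ and $z'$ of $\Lambda_\psi$, of controlled length, and an automorphism $\Theta$ representing an element of $\theta\langle\phi\rangle$, with the following property. For every leaf $\ell$ of $\Lambda_\phi$, the map $\Theta$ sends the $z$-markers of $\ell$, in order, onto the $z'$-markers of $\Theta\ell$.
\end{lem}

\begin{proof}
Let $\Theta$ represent $\theta$, and let $T'$ be the Cayley tree for the basis $\Theta^{-1}(A)$. In this basis $\phi$ is represented by an automorphism of size at most $n$. Apply Proposition~\ref{P:coord} to $T$ and to $T'$, with the same train track map. The two markings of $S$ differ by a power of $\Phi$. After multiplying $\Theta$ on the right by a power of $\Phi$, we may assume that they agree. We obtain maps $p$ and $p'$ from the realizations of each leaf in $T$ and $T'$ to its realization in the same tree $S$. Both satisfy parts (1) and (2) of the proposition.

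Put $d=Q^{10}$. For a controlled $s$, let $W$ be a leaf word of length $3Qs$ in $T$. It contains all leaf words of length $3s$ up to inversion. By Proposition~\ref{P:coord}(5) it has a program of size $M$ polynomial in $n$ and $\log s$. We can thus choose a controlled $s$ with $s>(10M+1)d$. As in the proof of Proposition~\ref{P:find}, there is a leaf word $v$ of length $s$ with $\per(v)>s/3$. By \eqref{E:space}, applied near the junctions of $W$, there are at most $10M$ leaf words $xvy$ with $|x|=|y|=s$.

Fix one of these words. For each of the others, record the least distance from $v$ at which it differs from the fixed one. There is an integer $t$ with $0\le t\le s-d$ such that no recorded distance lies in $(t,t+d]$. Let $z$ be the extension of $v$ by $t$ letters on each side in the fixed word, and let $J=[1,z]$. Then all leaves through $J$ contain the same extension $J^+$ of $J$ by $d$ edges on each side. Markers are more than $s/3$ apart and $|J^+|\le3s$. So no point of a leaf lies in more than $9$ translates of $J^+$ on that leaf. In particular $z$ is thin.

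On one leaf through $J$, consider the two vertices at distance $d/2$ outside $J$. Choose vertices of this leaf in $T'$ whose $p'$-images are within $Q$ of their $p$-images, and let $J'\subset T'$ be the segment between them. By parts (1) and (2), a leaf through $J^+$ contains $J'$, and a leaf through $J'$ contains $J$. So for every leaf $\ell$ and every $g\in F$,
\[
gJ\subset\ell_T\iff gJ'\subset\ell_{T'} .
\]
The same parts show that $p|_J$ and $p'|_{J'}$ do not depend on the leaf, and that $p'(J')$ lies in the interior of $p(J^+)$. Hence the label $z'$ of $J'$ is thin, and its length is controlled. Choose an interior vertex $x'$ of $J'$ whose $p'$-image is within $Q$ of the $p$-image of the middle of $J$. Since markers are more than $s/3$ apart, the points $gx'$ occur on $\ell_{T'}$ in the order of the markers $g$.

Now identify $T'$ with $T$ by $\Theta$. Then $J'$ becomes $[x,xz']$ for some $x\in F$, and the $z'$-markers of $\Theta\ell$ are the elements $\Theta(g)x$. Replacing $\Theta$ by $g\mapsto x^{-1}\Theta(g)x$ completes the proof.
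\end{proof}

\begin{thm}\label{T:conj}
The conclusions of Theorem~\ref{T:B} hold for $\phi$ and $\psi$ given by any automorphisms of size at most $n$.
\end{thm}

\begin{proof}
If $\psi$ is not fully irreducible, which we test by Theorem~\ref{T:detect}, then it is not conjugate to $\phi$. Otherwise compute models for $\phi$ and $\psi$, and their periodic forks. These represent the orbits of asymptotic pairs of leaves. There is at least one periodic fork, since a minimal lamination without periodic leaves has forks. Compute also the lists of Lemma~\ref{L:list} for $\phi$ and $\psi$, with $L$ the bound from Lemma~\ref{L:match}.

To a word $u$ of a list and an asymptotic pair we attach a tuple of elements of $F$, as follows. Read the $u$-code of the common ray of the pair, toward the common end. Write down each return the first time that it or its inverse appears. By Proposition~\ref{P:coord}(4), all returns appear, up to inversion, in an initial segment of controlled length. We compute such a segment by iterating the substitution on the fork, locating the start of the ray by a prefix comparison. So the tuple is computed in polynomial time. It generates $F$, by Lemma~\ref{L:gen}.

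For each tuple $(b_1,\dots,b_k)$ for $\phi$ and each tuple $(b_1',\dots,b_k')$ of the same length for $\psi$, we do the following. Using Theorem~\ref{T:fold}, express each $a\in A$ as a word in the $b_i$. Substitute $b_i'$ for $b_i$ in these words, to obtain an endomorphism $\Theta'$ of $F$. Using Theorem~\ref{T:fold} again, test whether $\Theta'$ is onto. If so, it is an automorphism, since $F$ is Hopfian, and we obtain its inverse. Test whether it conjugates $\phi$ to $\psi$ in $\Out(F)$, and output it if it does. All this takes polynomial time, and every output is a conjugator.

Conversely, let $\theta\phi\theta^{-1}=\psi$, and take $z,z',\Theta$ from Lemma~\ref{L:match}. Let $u,u'$ be words of the two lists equivalent to $z,z'$. Let $(\ell_1,\ell_2)$ be an asymptotic pair of $\Lambda_\phi$, so that $(\Theta\ell_1,\Theta\ell_2)$ is an asymptotic pair of $\Lambda_\psi$. The markers of the common ray of a pair are exactly the markers common to its two leaves. Therefore $\Theta$ sends the tuple attached to $u$ and $(\ell_1,\ell_2)$ to the tuple attached to $u'$ and $(\Theta\ell_1,\Theta\ell_2)$, up to simultaneous conjugation. For these two tuples, $\Theta'$ differs from $\Theta$ by an inner automorphism. So the algorithm outputs a representative of $\theta\langle\phi\rangle$.
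\end{proof}

\end{document}
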